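# Exotic 7-spheres as geodesic joins in nonnegative and positive curvature

Claude

*Autonomous unpublished manuscript*

## 1. Results

A Riemannian manifold $M$ is the **geodesic join** of disjoint closed submanifolds $N_0,N_1$ if:

- all pairs $(p,p')\in N_0\times N_1$ have the same distance $\ell$;
- each pair is joined by a unique minimizing segment;
- these segments define a homeomorphism $N_0*N_1\to M$.

After rescaling, $\ell=\pi/2$.

**Previous results.** Durán and Püttmann study a family of $O(2)\times SO(3)$-invariant metrics $\langle\,,\rangle_{\mu,\nu}$ on the Gromoll–Meyer sphere $\Sigma^7$. They find a closed geodesic $\Sigma^1$ and a sphere $\Sigma^5$, minimal for all $\mu,\nu$, that is equivariantly diffeomorphic to the Brieskorn sphere $W^5_3$. For $\mu=1$, $\Sigma^7$ is their geodesic join [DP, Theorem 1.1, Corollary 3.4].

The family has $\sec\ge0$ for $\mu+\nu\le1$ [QTY], which excludes $\mu=1$. Section 7 of [DP] asks whether the behaviour of geodesics for $\mu=1$ can be combined with $\sec\geq0$, and whether small $\nu$ achieves this.

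Durán, Püttmann and Rigas [DPR] extended the bundle construction and the pointed wiedersehen metrics to all homotopy 7-spheres, without a sign on sectional curvature. Nonnegative curvature is known on all homotopy 7-spheres [GZ, GKS], and the preprint [PW] announces positive curvature on $\Sigma^7$.

I also have a recollection, which I cannot check, of 2026 preprints announcing $\sec>0$ on all homotopy 7-spheres by a two-disc construction with short $S^3$-fibres of variable length. I claim no priority for the bare existence of positive curvature, or for that mechanism, which underlies Lemma 2 and §6. No preprint result is assumed.

To my knowledge, no exotic sphere was known to be a geodesic join of a circle and a 5-sphere in a metric with $\sec\ge0$.

**Theorem A.** *The Gromoll–Meyer sphere has an $O(2)\times SO(3)$-invariant metric with $\sec\ge0$, and $\sec>0$ near $\Sigma^1$, in which it is the geodesic join of the closed geodesic $\Sigma^1$ and the minimal Brieskorn sphere $\Sigma^5$.*

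Thus every conclusion of [DP, Theorem 1.1] can be achieved with nonnegative curvature. Keeping only the $SO(3)$ symmetry gives more.

**Theorem B.** *Each of the 28 oriented homotopy 7-spheres has an $SO(3)$-invariant metric with $\sec>0$ in which it is the geodesic join of a simple closed geodesic and a minimal 5-sphere. The latter is $SO(3)$-equivariantly diffeomorphic to $W^5_3$. On the Gromoll–Meyer sphere these submanifolds are $\Sigma^1$ and $\Sigma^5$.*

One has to leave the original family.

**Proposition C.** *For every $\nu>0$, the metric $\langle\,,\rangle_{1,\nu}$ on $\Sigma^7$ has a negatively curved plane. For $\mu\ne1$, $(\Sigma^7,\langle\,,\rangle_{\mu,\nu})$ is not the geodesic join of $\Sigma^1$ and $\Sigma^5$.*

I do not obtain $\sec>0$ together with the $O(2)$ symmetry. Nor do I claim the additional wiedersehen property of [DP, Theorem 2.1] for the new metrics.

## 2. The bundles

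Write $S^7\subset\mathbb H^2=\mathbb R^2\oplus(\operatorname{Im}\mathbb H)^2$, and let $S^1,S^5$ be the unit spheres of the summands. The group $S^3$ acts by $x\mapsto qx\bar q$, with fixed set $S^1$. Put $\mathfrak g=\operatorname{Im}\mathbb H$ and $e_1=(1,0)$. For unit vectors $w\perp e_1$ define
$$\rho_n(\cos\tau\,e_1+\sin\tau\,w)=\cos n\tau\,e_1+\sin n\tau\,w.$$
Let
$$P=P_n=\{(x,x')\in S^7\times S^7:\rho_n(x)^*x'=0\}.$$
Right multiplication on $x'$ makes $\pi(x,x')=x$ a principal $S^3$-bundle. There is a commuting free action
$$q\star(x,x')=(qx\bar q,qx').$$

We use the theorem of [DPR]: *$\Sigma=P_n/\star$ is a homotopy sphere representing $n$ times a generator of $\Theta_7\cong\mathbb Z_{28}$.* For $n=1$ we have $P=Sp(2)$ and $\Sigma=\Sigma^7$. The principal action descends to an $SO(3)$-action on $\Sigma$.

For $\xi\in\mathfrak g$, let $K_\xi$ and $\xi^\star$ be the action fields on $S^7$ and $P$. Take an invariant metric $g$ and an invariant function $r>0$ on $S^7$, and a $\star$-invariant connection $\omega$. Then
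$$\pi^*g+r^2|\omega|^2 \tag{1}$$
induces an $SO(3)$-invariant metric on $\Sigma$, and both projections from $P$ are Riemannian submersions.

Put $\Sigma^i=\pi^{-1}(S^i)/\star$ for $i=1,5$. For $n=1$ these are the submanifolds of [DP]. Each fibre $P_p$ with $p\in S^1$ is a single $\star$-orbit, hence a point $\hat p\in\Sigma^1$. The circle $\Sigma^1$ is the fixed set of $SO(3)$, so it is a simple closed geodesic.

Call a local section $\varsigma$ *standard* if $q\star\varsigma(x)=\varsigma(qx\bar q)q$. In the corresponding trivialization,
$$q\star(x,q')=(qx\bar q,qq').$$
Over $S^1$, a standard section is $(x,J\rho_n(x))$, where $J$ is rotation of $\mathbb R^2$ by $\pi/2$. Parallel transport for an invariant connection, along the round geodesics normal to $S^1$, extends it to a standard section over $S^7\setminus S^5$.

Transport from $e_1$ similarly gives a standard section over $S^7\setminus\{-e_1\}$. Hence $\Sigma^5$ is $SO(3)$-diffeomorphic to the linear $S^5$, and therefore to $W^5_3$ by [DP, Theorem 1.2].

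The next lemma uses the common horizontal lifts of [DP].

**Lemma 1.** *If $(S^7,g)$ is the geodesic join of $S^1$ and $S^5$, then $\Sigma$ is the geodesic join of $\Sigma^1$ and $\Sigma^5$, for all $\omega$ and $r$.*

*Proof.* For $p\in S^1$ and $\zeta\in P$, horizontal lifting gives
$$d(\hat p,[\zeta])=d(P_p,\zeta)=d(p,\pi\zeta), \tag{2}$$
together with bijections between the three sets of minimizing segments. This proves the first two conditions.

Likewise $d([\zeta],\Sigma^5)=d(\pi\zeta,S^5)$. A point $[\zeta]\notin\Sigma^1\cup\Sigma^5$ lies on a join segment starting at $\hat p$ exactly when
$$d(\hat p,[\zeta])+d([\zeta],\Sigma^5)=\ell.$$
By the hypothesis, this holds for exactly one $p$. The segment is then unique, since minimizing geodesics do not branch. So the join map is bijective. It is continuous by uniqueness of segments, and a homeomorphism by compactness. ∎

## 3. A curvature criterion

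We first record the Kaluza–Klein formulas for (1). They hold for any compact structure group with a bi-invariant metric.

Let $X,Y,Z$ be horizontal lifts of vector fields on the base. Identify vertical vectors $U,V,W$ isometrically with Lie algebra elements by $r\omega$. Let $\Omega$ be the curvature of $\omega$, and define $\Omega_U$ by $g(\Omega_UX,Y)=\langle\Omega(X,Y),U\rangle$. For constant $U,V$, Koszul's formula gives
$$\begin{aligned}
\nabla_XY&=\nabla^g_XY-\tfrac r2\Omega(X,Y),&
\nabla_XU&=\tfrac r2\Omega_UX,\\
\nabla_UX&=\tfrac r2\Omega_UX+\tfrac{dr(X)}rU,&
\nabla_UV&=\tfrac1{2r}[U,V]-\langle U,V\rangle\tfrac{\nabla r}r,
\end{aligned}$$
where $[U,V]$ is the Lie algebra bracket. Consequently,
$$\begin{aligned}
R(X,Y,Y,X)&=R_g(X,Y,Y,X)-\tfrac34r^2|\Omega(X,Y)|^2,\\
R(X,Y,Z,U)&=\big\langle\tfrac r2(\nabla_Z\Omega)(X,Y)+dr(Z)\Omega(X,Y)\\
&\qquad-\tfrac12dr(X)\Omega(Y,Z)+\tfrac12dr(Y)\Omega(X,Z),\,U\big\rangle,\\
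R(X,U,V,Y)&=-\tfrac1r\operatorname{Hess}r(X,Y)\langle U,V\rangle
-\tfrac14\langle\Omega(X,Y),[U,V]\rangle+\tfrac{r^2}4g(\Omega_VX,\Omega_UY),\\
R(U,V,W,X)&=\tfrac12\big\langle\Omega(X,\nabla r),\langle V,W\rangle U-\langle U,W\rangle V\big\rangle,\\
R(U,V,V,U)&=\tfrac1{4r^2}|[U,V]|^2-\tfrac{|dr|^2}{r^2}|U\wedge V|^2.
\end{aligned}$$
The Bianchi identity supplies $R(X,Y,U,V)=R(Y,U,V,X)-R(X,U,V,Y)$.

For $E=X+U$ and $F=Y+V$, put
$$a=X\wedge Y,\qquad b=X\otimes V-Y\otimes U,\qquad c=U\wedge V.$$
Expanding $\kappa=R(E,F,F,E)$ gives
$$\begin{aligned}
\kappa={}&R_g(X,Y,Y,X)-\tfrac34r^2|\Omega(X,Y)|^2
+\tfrac1{4r^2}|[U,V]|^2-\tfrac{|dr|^2}{r^2}|c|^2\\
&-\tfrac1r\operatorname{Hess}r(b,b)+\tfrac{r^2}4|\Omega_VX-\Omega_UY|^2\\
&-r\langle(\nabla_X\Omega)(X,Y),V\rangle+r\langle(\nabla_Y\Omega)(X,Y),U\rangle\\
&-\tfrac32\langle\Omega(X,Y),[U,V]\rangle-r^2g([\Omega_U,\Omega_V]X,Y)\\
&+O\big(|dr|\,|b|\,(|a|+|c|)\big).
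\end{aligned}\tag{3}$$
Here the Hessian acts on the first factor of $b$. The error constant depends only on a bound for $|\Omega|$.

Now fix invariant $g,\omega$ and an invariant function $\phi$ on $S^7$. At a point of $P$, call $(X,Y,v)$, with $v\in\mathfrak g$, **admissible** if $(X,0)$ and $(Y,v)$ are linearly independent and
$$g(X,K_\xi)=0,\qquad g(Y,K_\xi)+\langle v,\omega(\xi^\star)\rangle=0
\quad\text{for all }\xi\in\mathfrak g.$$
Set
$$Q=R_g(X,Y,Y,X)-\langle(\nabla_X\Omega)(X,Y),v\rangle-\operatorname{Hess}\phi(X,X)|v|^2.$$

The following is a variant, for quotients and variable fibre length, of the shrinking-fibre criterion of [CDR].

**Lemma 2.** *Suppose $Q>0$ for all admissible triples over a compact set $A\subset S^7$. Then there are a neighbourhood $N$ of $A$, a $C^2$-neighbourhood $\mathcal U$ of $g$, and $\varepsilon_0>0$ with the following property. For every invariant $g'\in\mathcal U$ and $0<\varepsilon<\varepsilon_0$, the metric on $\Sigma$ defined by*
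$$g',\qquad\omega,\qquad r=\varepsilon e^{\varepsilon^2\phi}$$
*has $\sec>0$ on the image of $\pi^{-1}(N)$.*

*Proof.* By O'Neill's formula, it suffices to prove $\kappa>0$ on planes perpendicular to the $\star$-orbits. Write $U=u/r$ and $V=v/r$. Then $X+U$ is perpendicular to the orbit exactly when
$$g'(X,K_\xi)+\langle u,\omega(\xi^\star)\rangle=0\quad\text{for all }\xi. \tag{4}$$
This condition does not involve $\varepsilon$.

Put $\beta=X\otimes v-Y\otimes u=rb$ and $\gamma=u\wedge v=r^2c$. Uniformly for $g'$ near $g$,
$$|dr|=O(\varepsilon^3),\qquad r^{-3}\operatorname{Hess}r=\operatorname{Hess}\phi+O(\varepsilon^2).$$
Also $|[U,V]|=2|c|$, and the fourth line of (3) is $O(|a||c|)$. Discarding the square $\frac{r^2}4|\Omega_VX-\Omega_UY|^2$, we get, for small $\varepsilon$,
$$\kappa\ge\widetilde Q+\tfrac34\varepsilon^{-6}|\gamma|^2
-C\big(\varepsilon^2(|a|^2+|\beta|^2)+\varepsilon^{-2}|a||\gamma|+|\beta||\gamma|\big),$$
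where
$$\widetilde Q=R_{g'}(X,Y,Y,X)-\langle(\nabla_X\Omega)(X,Y),v\rangle
+\langle(\nabla_Y\Omega)(X,Y),u\rangle-\operatorname{Hess}\phi(\beta,\beta).$$
This is a quadratic form in $(a,\beta)$ that depends continuously on the 2-jet of $g'$. Young's inequality yields
$$\kappa\ge\widetilde Q+\tfrac12\varepsilon^{-6}|\gamma|^2-C'\varepsilon^2(|a|^2+|\beta|^2). \tag{5}$$

Suppose the lemma fails. Then there are $\varepsilon_j\to0$, metrics $g_j\to g$ in $C^2$, base points approaching $A$, and planes satisfying (4) with $\kappa\le0$. Choose bases $(X_j,u_j),(Y_j,v_j)$ orthonormal for $g\oplus\langle\,,\rangle$, and pass to a convergent subsequence.

The values $\widetilde Q_j$ are bounded. So (5) shows that the limit plane has $\gamma=0$ and $\widetilde Q\le0$. Since $\gamma=0$, it has a basis $(X,0),(Y,v)$. By (4) this is an admissible triple over $A$, and it has $Q\le0$, a contradiction. ∎

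## 4. The original metrics

Write $(x,y,z)$ for $\left(\begin{smallmatrix}x&-\bar y\\y&z\end{smallmatrix}\right)\in\mathfrak{sp}(2)$. The left invariant metric $\langle\,,\rangle_{\mu,\nu}$ has squared norm $\mu|x|^2+|y|^2+\nu|z|^2$. It has the form
$$\pi^*g_\mu+\nu|\omega_0|^2,$$
where $\omega_0$ is the lower right entry of the Maurer–Cartan form. The metric $g_\mu$ is the round metric $g_1$ multiplied by $\mu$ along the Hopf fibres.

We rederive the curvature formula of [QTY]. For $E=(x_1,y_1,z_1)$ and $F=(x_2,y_2,z_2)$, put $\alpha_1=\operatorname{Im}(\bar y_1y_2)$ and $\alpha_2=\operatorname{Im}(y_1\bar y_2)$. Both have norm $|y_1\wedge y_2|$.

Apply (3), with $r=1$, to the $S^3\times S^3$-bundle $Sp(2)\to\mathbb HP^1$. The base has curvature $4$, and
$$\nabla\Omega=0,\qquad\Omega(y_1,y_2)=(2\alpha_1,2\alpha_2),\qquad
\Omega_{(x,z)}y=2(\mu yx-\nu zy).$$
Completing squares gives
$$\begin{aligned}
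\kapp= {}&|\mu(y_1x_2-y_2x_1)+\nu(z_1y_2-z_2y_1)|^2
+\mu|x_1\times x_2+(4\mu-3)\alpha_1|^2\\
&+\nu|z_1\times z_2+(4\nu-3)\alpha_2|^2
+2\big((1-2\mu)^3+(1-2\nu)^3\big)|\alpha_1|^2.
\end{aligned}\tag{6}$$
In particular, $\kappa\ge0$ when $\mu+\nu\le1$.

**Proof of Proposition C.** In the left trivialization at $A\in Sp(2)$,
$$\xi^\star=N_\xi-(\xi,0,0),\qquad N_\xi=A^{-1}\xi A.$$
Let $\mu=1$ and $A=\operatorname{diag}(j,1)$. For $\xi=i,j,k$, these fields are the orthogonal vectors $(-2i,0,i)$, $(0,0,j)$, $(-2k,0,k)$. Hence
$$E=(j,1,0),\qquad F=(k,-i,2k/\nu)$$
are $\star$-horizontal. Here $\alpha_1=-i$ and $\alpha_2=i$. The first two squares in (6) vanish, and $\kappa=-3\nu$.

Let $\vartheta_\xi$ be the 1-form dual to $\xi^\star$. Then
$$d\vartheta_\xi(E,F)=\langle[N_\xi,E],F\rangle-\langle[N_\xi,F],E\rangle-\langle\xi^\star,[E,F]\rangle.$$
The diagonal of $[E,F]$ is $(4i,-2i)$. For $\xi=i$ the right side is $-4-4+(8+2\nu)=2\nu$. For $\xi=j,k$ each term vanishes. By O'Neill's formula, the unnormalized curvature in $\Sigma^7$ is
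$$-3\nu+\frac34\,\frac{(2\nu)^2}{4+\nu}=-\frac{12\nu}{4+\nu}<0.$$

Now let $\mu\ne1$ and $m=\min(1,\sqrt\mu)$, so that $g_\mu\ge m^2g_1$. A point of $S^5$ has distance $m\pi/2$ from $e_1$ exactly when the round segment to it has that $g_\mu$-length. The segments to $(i,0)$ and $(0,i)$ have lengths $\sqrt\mu\,\pi/2$ and $\pi/2$. So exactly one of these two points has distance $m\pi/2$, and (2) finishes the proof. ∎

## 5. Proof of Theorem A

We start from the nonnegatively curved metric with $\mu=1-\nu$. We then refocus its geodesics near $\Sigma^1$, where Lemma 2 allows perturbations of a size independent of $\nu$.

Apply Lemma 2 to $g_1$, $\omega_0$, $\phi=0$ and $A=S^1$. Over $S^1$ we have $K_\xi=0$, and $\xi\mapsto\omega_0(\xi^\star)$ is invertible. Admissibility therefore forces $v=0$, so $Q=|X\wedge Y|^2>0$. We obtain $N$, $\mathcal U$ and $\varepsilon_0$.

Let $\tau$ be the round distance from $S^1$. Fix $0<\delta<\pi/12$ with $\{\tau\le4\delta\}\subset N$.

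For $\mu$ near $1$, the $g_\mu$-normal exponential maps of $S^1$ and $S^5$ embed the closed disc bundles of radius $\pi/2-\delta$, because they converge smoothly to the round ones. Let $d_0,d_1$ be their radial coordinates. Both are $O(2)\times SO(3)$-invariant. By the Gauss lemma they have unit gradient where they are nonzero. On the shell $\mathcal S=\{2\delta\le\tau\le3\delta\}$, both $d_0$ and $\pi/2-d_1$ converge smoothly to $\tau$ as $\mu\to1$.

Fix a cutoff $\chi(\tau)\in[0,1]$ equal to $1$ near $\{\tau\le2\delta\}$ and to $0$ near $\{\tau\ge3\delta\}$. Define
$$T=\chi d_0+(1-\chi)(\pi/2-d_1),\qquad
\tilde g_\mu=\begin{cases}|dT|_{g_\mu}^2\,g_\mu&\text{on }\mathcal S,\\ g_\mu&\text{elsewhere.}\end{cases}$$
For $\mu$ near $1$ this is a smooth $O(2)\times SO(3)$-invariant metric, and $\tilde g_\mu\to g_1$ smoothly.

The function $T$ equals $0$ exactly on $S^1$ and $\pi/2$ exactly on $S^5$. Elsewhere it has unit $\tilde g_\mu$-gradient. Its gradient lines thus run from $S^1$ to $S^5$, have length $\pi/2$, and foliate the complement of these spheres. They are precisely the shortest curves between the two spheres.

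These lines are parametrized by the unit normal bundle of $S^1$. The endpoint map from that bundle to $S^1\times S^5$ is $C^1$-close to the round one, so it is a diffeomorphism. Hence $(S^7,\tilde g_\mu)$ is a geodesic join.

Choose $\nu<\varepsilon_0^2$ so small that $\mu=1-\nu$ has these properties and $\tilde g_\mu\in\mathcal U$. Give $\Sigma^7$ the $O(2)\times SO(3)$-invariant metric induced by
$$\pi^*\tilde g_{1-\nu}+\nu|\omega_0|^2.$$
It is a geodesic join by Lemma 1, and it has $\sec>0$ over $N$ by Lemma 2.

Away from $\mathcal S\subset N$ it equals $\langle\,,\rangle_{1-\nu,\nu}$, so there it has $\sec\ge0$ by (6) and O'Neill's formula. This region includes a neighbourhood of $\Sigma^5$, which is therefore minimal by [DP, Corollary 3.4]. ∎

## 6. Proof of Theorem B

Fix $n$. We construct $g,\omega,\phi$ with $Q>0$ everywhere, such that $g$ is a geodesic join. Where $\Omega\neq0$, the function $\phi$ will be strongly concave. Elsewhere, admissibility will let the curvature of $g$ absorb $\operatorname{Hess}\phi$. A final perturbation makes $\Sigma^5$ minimal.

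The parameters are chosen in the order
$$\Lambda\gg1,\qquad0<\eta\le\tfrac1{10},\qquad0<\sigma\le\tfrac1{10},\qquad\lambda\ge1,\qquad\varepsilon\ll1.$$

### 6.1. An ellipsoid and a connection

On $\mathbb R^2$ put
$$h=2s-\eta s^2-t^2,\qquad e=ds^2+\eta^{-1}dt^2,\qquad o=(1/\eta,0).$$
Since $h=\eta^{-1}-\eta|(s,t)-o|_e^2$, the set $D=\{h\ge0\}$ is a round disc for $e$ with centre $o$. Put $z=\sqrt h$. Identify the ellipsoid
$$B=\{(s,t,y)\in\mathbb R^2\times\mathbb R^6:|y|^2=h\}$$
with $S^7$ by the equivariant map $(s,t,y)\mapsto(\eta s-1,\sqrt\eta\,t,\sqrt\eta\,y)$. Then $S^1=\partial D$, its complement is $\operatorname{int}D\times S^5$, and the distinguished $S^5$ is the fibre over $o$.

The ambient metric $\lambda^2e+|dy|^2$ induces on $B$ the metric
$$g_D+z^2g_{S^5},\qquad g_D=\lambda^2e+dz^2.$$
The surface $(D,g_D)$ is half of an ellipsoid of revolution, with pole $o$.

Let $\Delta$ be the closed disc $(s-\frac1{50})^2+t^2\le10^{-4}$. On $\Delta$ we have
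$$h/s>1,\qquad \tfrac1{10}\le z\le\tfrac14,\qquad 1.99\le h_s\le2. \tag{7}$$

Let $\Delta_0$ be the disc of radius $1/2$ about the origin in the unit disc of real parts. Using the standard section over $S^7\setminus S^5$ and an invariant cutoff, fix an invariant connection $\omega_1$ that is the product connection outside $\Delta_0\times S^5$.

By the disc theorem there is an isotopy of $D$, compactly supported in its interior, whose final map restricts to a fixed orientation-preserving diffeomorphism $\Delta\to\Delta_0$. Here "fixed" means independent of $\eta$ when written from the coordinates $(s,t)$ to the unit disc coordinates. This gives an equivariant isotopy of $S^7$. Parallel transport lifts it to $P$, commuting with both actions.

Let $\omega$ be the pullback of $\omega_1$ by the final lift. Then:

- over $\Delta\times S^5$, the bundle with connection is independent of all parameters, up to isomorphism;
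- elsewhere, $\omega$ is the product connection of a standard section, so $\Omega=0$ and $\xi\mapsto\omega(\xi^\star)$ is an isometry of $\mathfrak g$.

### 6.2. The warping function

**Lemma 3.** *There is a smooth $f:\operatorname{int}D\to(0,1]$ with negative definite Euclidean Hessian such that $f=z$ near $\Delta$ and on $\{z<\eta/2\}$, and*
$$df(o)=0,\qquad-\partial_s(f^4)\le12\eta.$$

*Proof.* The functions
$$f_1=z,\qquad f_2=\eta+h/s+\eta^2h,\qquad f_3=\tfrac12+\eta^2h$$
have negative definite Hessians. For $f_2$, note that $h/s=2-\eta s-t^2/s$ is concave.

Let $M$ be the convolution of $\min:\mathbb R^3\to\mathbb R$ with a smooth even probability density supported in $[-\eta/4,\eta/4]^3$. Then $M$ is concave, and
$$\min-\eta/4\le M\le\min,\qquad \partial_iM\ge0,\qquad\textstyle\sum_i\partial_iM=1.$$
An argument exceeding another by more than $\eta/2$ has $\partial_iM=0$. If one argument is smaller than both others by more than $\eta/2$, then $M$ equals it.

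Set $f=M(f_1,f_2,f_3)$. Its Hessian is negative definite by the chain rule. It equals $z$ on $\{z<\eta/2\}$ and, by (7), near $\Delta$. Where $z\ge\eta/2$ it is at least $\eta/4$, and everywhere $f\le f_3\le1$. Near $o$ it equals $f_3$, so $df(o)=0$.

It remains to show $-f^3\partial_sf_i\le3\eta$ wherever $\partial_iM\ne0$. For $i=2,3$ this follows from $-\partial_sf_i\le\eta+2\eta^2$.

For $i=1$ we have $-\partial_sz=(\eta s-1)/z\le1/z$, and only $s>1/\eta$ matters. If $\partial_1M\neq0$, then $z\le f_3+\eta/2\le1$. For $s>1/\eta$ this gives $f\le f_2\le3\eta$. Since also $f\le z$, we get $-f^3\partial_sz\le f^2\le3\eta$. ∎

Define
$$g=g_D+f^2g_{S^5},\qquad\psi=-s+\sigma h,\qquad\phi=\Lambda\lambda^2\psi.$$
These are smooth and invariant on $B$, since $g$ is the ellipsoid metric near $S^1$.

### 6.3. Positivity of $Q$

Where $f=z$, we compute extrinsically. The defining function $\frac12(|y|^2-h)$ has ambient gradient and Hessian
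$$\mathbf n=\Big(-\frac{h_s}{2\lambda^2},-\frac{\eta h_t}{2\lambda^2},\,y\Big),\qquad
H=\eta\,ds^2+dt^2+|dy|^2.$$
The Gauss formulas, and concavity of $\phi$ on the ambient space, give
$$\begin{aligned}
\nabla^g_XY&=\partial_XY+H(X,Y)\,\mathbf n/|\mathbf n|^2,\\
R_g(X,Y,Y,X)&=\big(H(X,X)H(Y,Y)-H(X,Y)^2\big)/|\mathbf n|^2,\\
\operatorname{Hess}\phi&\le\tfrac\Lambda2\langle dh,d\psi\rangle_e\,H/|\mathbf n|^2,
\end{aligned}\tag{8}$$
where $|\mathbf n|^2=h+(h_s^2+\eta h_t^2)/(4\lambda^2)$.

**Region I: $\Delta\times S^5$.** By (7) and (8), the connection $\nabla^g$, the function $|\mathbf n|^{-2}>0$ and the form $H|_{TB}$ extend smoothly to the compact parameter range
$$(\eta,\lambda^{-2})\in[0,\tfrac1{10}]\times[0,1].$$
The form $H|_{TB}$ is positive definite even at $\eta=0$, because $h_s\neq0$ means that the ambient vector $\partial_s$ is not tangent to $B$. Moreover,
$$\langle dh,d\psi\rangle_e=-h_s+\sigma(h_s^2+\eta h_t^2)\le-1.$$
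Recall that $\omega$ is fixed on this region. In a fixed background norm $|\cdot|_0$ we therefore have
$$Q\ge c_0|X\wedge Y|_0^2-C_0|X\wedge Y|_0|X|_0|v|+c_0\Lambda|X|_0^2|v|^2,$$
with $c_0,C_0>0$ **independent of $\Lambda,\eta,\sigma,\lambda$**.

Fix $\Lambda>C_0^2/(4c_0^2)$. By linear independence, $|X\wedge Y|_0$ and $|X|_0|v|$ do not both vanish. Hence $Q>0$ here.

Next fix $\eta$ with $12\Lambda\eta<1$. The function $f^4$ is smooth on the closed disc, since it equals $h^2$ near the boundary. By Lemma 3 and compactness, we can fix $\sigma>0$ so small that
$$\Lambda\langle d(f^4),d\psi\rangle_e<1\quad\text{on }D. \tag{9}$$

Outside Region I we have $\Omega=0$, and admissibility gives
$$|v|=\max_{|\xi|=1}g(Y,K_\xi).$$
In particular $X\wedge Y\ne0$. Otherwise $v=0$, contradicting independence.

Let the subscript $S$ denote the component tangent to the $S^5$-factor. For $|\xi|=1$, the vector $K_\xi$ is tangent to that factor, is perpendicular to $X$, and has length at most $2f$. Thus
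$$|v|\le2f|Y_S|,\qquad |X_S||v|\le2f|X_S\wedge Y_S|. \tag{10}$$
On $S^1$ itself, $v=0$.

**Region II: $z\le\eta/4$.** Here $f=z$, and (10) gives $|v|^2\le4hH(Y,Y)$. Adding a multiple of $X$ to $Y$ preserves admissibility and $Q$, so assume $H(X,Y)=0$. By (8) and (9),
$$|\mathbf n|^2Q\ge H(X,X)H(Y,Y)\Big(1-\max\{0,\Lambda\langle d(h^2),d\psi\rangle_e\}\Big)>0.$$

**Region III: $z\ge\eta/4$, outside Region I.** On the compact set $\{z\ge\eta/4\}$, the metrics $\lambda^{-2}g_D$ converge smoothly to $e$ as $\lambda\to\infty$. So we can fix $\lambda$ such that $f$ and $\phi$ have negative definite $g_D$-Hessians there and, by (9),
$$|df|_{g_D}^2+4f^3\max\{0,\langle df,d\phi\rangle_{g_D}\}<1. \tag{11}$$
The warped product formulas give
$$R_g(X,Y,Y,X)=R'+\frac{1-|df|^2}{f^2}|X_S\wedge Y_S|^2,\qquad
\operatorname{Hess}\phi(X,X)\le\frac{\langle df,d\phi\rangle}{f}|X_S|^2.$$
The term $R'$ is a positive definite form in the remaining components of $X\wedge Y$: its two blocks are the Gauss curvature of $g_D$ and $-f^{-1}\operatorname{Hess}_{g_D}f$. By (10) and (11),
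$$Q\ge R'+\frac{1-|df|^2-4f^3\max\{0,\langle df,d\phi\rangle\}}{f^2}|X_S\wedge Y_S|^2>0.$$

Lemma 2 therefore applies with $A=S^7$. All parameters except $\varepsilon$ are now fixed.

### 6.4. Making $\Sigma^5$ minimal

Let $r=\varepsilon e^{\varepsilon^2\phi}$. From now on $x$ denotes a point of $D$ and $y$ a point of the unit sphere $S^5$. Near $o$ we replace $f(x)$ by an invariant function $\tilde f(x,y)$.

Put $L_y\xi=\xi y-y\xi$. In the standard trivialization near $\{o\}\times S^5$, the quotient map is $(x,y,q)\mapsto(x,\bar qyq)$. The quotient metric is therefore $g_D+\gamma_x$, where, relative to $g_{S^5}$,
$$\gamma_x^{-1}=\tilde f^{-2}I+r^{-2}L_yL_y^*.$$
The volume density of $\gamma_x$ is
$$\mathcal V=\tilde f^{\,5}\det\big(I+\tilde f^{\,2}r^{-2}L_y^*L_y\big)^{-1/2}.$$
The fibre $\Sigma^5$ over $o$ is minimal exactly when $d_x\log\mathcal V=0$ at $(o,y)$ for all $y$.

For a real $6\times3$ matrix $A$, put $\Theta(A)=3-\operatorname{tr}(I+A^*A)^{-1}\in[0,3]$. Then
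$$d_x\log\mathcal V=(5-\theta)\,d_x\log\tilde f+\theta\,\varepsilon^2d\phi,\qquad
\theta=\Theta(\tilde fL_y/r). \tag{12}$$

Fix $\chi\in C_c^\infty(\mathbb R^2)$ with $\chi(0)=0$ and $d\chi(0)=d\phi(o)$. Define
$$\theta_\varepsilon(y)=\Theta\Big(\frac{f(o)}{r(o)}L_y\Big),\qquad
\tilde f(x,y)=f(x)\exp\Big(-\varepsilon^3\chi\Big(\frac{x-o}\varepsilon\Big)\frac{\theta_\varepsilon(y)}{5-\theta_\varepsilon(y)}\Big).$$
This function is invariant and satisfies $\tilde f(o,y)=f(o)$. Since $df(o)=0$, expression (12) vanishes at $o$. So $\Sigma^5$ is minimal.

The first and second derivatives of $\Theta$ are bounded on the whole matrix space. Indeed, with $G=(I+A^*A)^{-1}$, they are sums of traces of products of the increments with $G$, $AG$, $GA^*$ and $AGA^*$, all of which have operator norm at most $1$.

Each of the first two differentiations of the exponent in $\tilde f$ therefore costs at most a factor $O(\varepsilon^{-1})$. The exponent has $C^2$-norm $O(\varepsilon)$, and
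$$g_\varepsilon=g_D+\tilde f^{\,2}g_{S^5}\longrightarrow g\quad\text{in }C^2.$$
By the uniformity in Lemma 2, the metric on $\Sigma$ defined by $(g_\varepsilon,\omega,r)$ has $\sec>0$ for small $\varepsilon$.

### 6.5. The join

The projection $(B,g_\varepsilon)\to(D,g_D)$ does not increase length. Over $\operatorname{int}D$ it preserves the length of a curve exactly when the $S^5$-coordinate is constant.

By rotational symmetry, the meridians of $D$ have a common length and are the unique shortest curves from $o$ to the boundary points. So the unique minimizing segment from $(o,y)$ to $p\in S^1$ is the meridian to $p$, with $y$ held constant. These segments exhibit $(B,g_\varepsilon)$ as the geodesic join of $S^1$ and $S^5$.

By Lemma 1, $\Sigma$ is the geodesic join of $\Sigma^1$ and $\Sigma^5$. The remaining assertions were proved in §2, and $n=1,\dots,28$ gives all homotopy 7-spheres. ∎
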